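\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\ov{\overline}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Global controllability of the KP equations from any open set]{Global internal controllability of the Kadomtsev-Petviashvili I and II equations from an arbitrary open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the internal control of the Kadomtsev-Petviashvili equations on $\T^2$. For both KP-I and KP-II, we prove that any two states of $H^s(\T^2)$, $s>2$, with zero horizontal mean can be joined exactly, in any time, by a source supported in any non-empty open set. The states need not be small and there is no geometric condition. This is a nonlinear effect: the source creates a shear flow which bends the trapped rays into the control region. We also prove that exact controllability from a horizontal strip fails if the nonlinear term is removed, or if the source is required to have zero horizontal mean.
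\end{abstract}

\maketitle

\section{Introduction}

The Kadomtsev-Petviashvili equations
\begin{equation}\label{kp}
\partial_x(\partial_tu+\partial_x^3u+u\partial_xu)+\sigma\partial_y^2u=0
\end{equation}
were derived in \cite{KP} to describe long waves which travel in the $x$ direction and vary slowly in $y$. One speaks of KP-I when $\sigma<0$ and of KP-II when $\sigma>0$. We treat the two cases together, for real solutions on $\T^2=(\R/2\pi\Z)^2$. The coefficient $\sigma$ is any non-zero real number, so other periods are covered by scaling.

The two Cauchy problems are of different natures. Bourgain \cite{B93} solved KP-II globally in $L^2(\T^2)$ by a contraction argument. The KP-I equation behaves as a quasilinear equation, as Molinet, Saut and Tzvetkov \cite{MST} showed on $\R^2$, and its periodic theory is due to Ionescu and Kenig \cite{IK}. The energy method gives local well-posedness in $H^s$, $s>2$, for either sign \cite{IN}. Denote the horizontal mean by
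$$\langle u\rangle(y)=\frac1{2\pi}\int_\T u(x,y)\,dx.$$
A solution of \eqref{kp} satisfies $\partial_y^2\langle u\rangle=0$. With the normalization $\int_{\T^2}u=0$, the phase space is therefore
$$H_0^s:=\{u\in H^s(\T^2):\langle u\rangle=0\},\qquad L_0^2:=H_0^0,$$
and $\partial_x^{-1}$ is well defined on it.

We consider the following question. Let $\omega\subset\T^2$ be open, $T>0$ and $u_0,u_1\in H_0^s$. Can one find a source $f$, supported in $\omega$, for which the solution of
\begin{equation}\label{control}
\begin{cases}
\partial_x(\partial_tu+\partial_x^3u+u\partial_xu)+\sigma\partial_y^2u=f,\quad (t,x,y)\in(0,T)\times\T^2,\\
\int_{\T^2}u(t)\,dxdy=0,\qquad u|_{t=0}=u_0,
\end{cases}
\end{equation}
exists up to time $T$ and satisfies $u(T)=u_1$?

The control theory of the periodic KP equations began with Rivas and Sun \cite{RS}, who worked with the non-local form
\begin{equation}\label{nonlocal}
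\partial_tu+\partial_x^3u+\sigma\partial_x^{-1}\partial_y^2u+u\partial_xu=F,\qquad \langle F\rangle=0.
\end{equation}
This is the case $f=\partial_xF$ of \eqref{control}. They proved that KP-II is exactly controllable from a vertical strip for small data in $L_0^2$, and that its linearization is not exactly controllable from a horizontal strip in any time. Sun \cite{Sun} obtained the corresponding linear results for KP-I. There are also results on the boundary control of linear KP-II \cite{CGM}, and on small solutions of a fifth order KP equation \cite{CN}. To our knowledge, large data, the nonlinear KP-I equation, and regions which miss a horizontal circle have not been treated.\footnote{Comments left in the arXiv source of \cite{RS} raise the questions of general regions, large data and KP-I. They propose to put the control in the equation before dividing by $\partial_x$, as in \eqref{control}, and they predict that the linear problem is controllable exactly when $\omega$ meets every horizontal geodesic.} For the KdV equation, Laurent, Rosier and Zhang \cite{LRZ} control large data in a time which depends on their size, and Chapouly \cite{Ch} does so in any time with an additional control acting on the whole interval.

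Our main result answers the question with no restriction on the region, the time, the size of the data or the sign of $\sigma$.

\begin{theorem}\label{main}
Let $\sigma\neq0$, $s>2$, $T>0$, and let $\omega\subset\T^2$ be a non-empty open set. For any $u_0,u_1\in H_0^s$ there exists $f\in L^2((0,T);H^{s-1}(\T^2))$, supported in $[0,T]\times\omega$, such that \eqref{control} has a unique solution $u\in C([0,T];H^s(\T^2))$, and this solution satisfies $u(T)=u_1$.
\end{theorem}

In particular $\omega$ may be a small disc, or the horizontal strip of the counterexample in \cite{RS}. Our second result shows that two ingredients are then indispensable: the nonlinear term, and the horizontal mean of the source.

\begin{theorem}\label{negative}
Let $\sigma\neq0$, $s>2$, $u_0\in H_0^s$, and assume that $\ov\omega$ is disjoint from some circle $\T\times\{y_0\}$. Consider the states $u(T)\in H_0^s$ reached by solutions $u\in C([0,T];H^s)$ of \eqref{control}, for all $T>0$ and all $f\in L^2((0,T);H^{s-1})$ supported in $[0,T]\times\omega$. These states form a meagre subset of $H_0^s$ in each of the following cases:
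\begin{enumerate}
\item[(i)] the term $u\partial_xu$ is removed from the equation;
\item[(ii)] only sources with $\langle f\rangle=0$ are allowed.
\end{enumerate}
\end{theorem}

\begin{remark}
Case (ii) contains \eqref{nonlocal}. It thus extends the negative result of \cite{RS} to the nonlinear equations in $H^s$, with controls of any size, and it shows that Theorem \ref{main} has no counterpart for the form \eqref{nonlocal}.
\end{remark}

\begin{remark}
The regularity of $f$ corresponds to $F\in L^2((0,T);H^s)$ in \eqref{nonlocal}, so no derivative is lost. The condition $s>2$ comes from the energy method, which allows us to handle both signs. We do not reach $L^2$ for KP-II, and we give no estimate of the cost of the control.
\end{remark}

The mechanism is the following. A wave packet of frequency $(k,l)$ has vertical velocity $2\sigma l/k$. When $|l|\ll|k|$ it turns around a horizontal circle and may never see $\omega$, which is the obstruction found in \cite{RS}. Now the mean $m=\langle u\rangle$ of a solution of \eqref{control} satisfies $\sigma\partial_y^2m=\langle f\rangle$. Away from the horizontal circles which meet $\omega$ it is an affine function of $y$, and its slope is at our disposal. Through the nonlinear term, this shear gives the packet the vertical acceleration $-2\sigma\partial_ym$, which does not depend on its frequency. This reflects the invariance of \eqref{kp} on the plane under accelerated translations in $y$, see \cite{DKLW}. A strong shear therefore sends every packet across the horizontal circles which meet $\omega$, and horizontal dispersion then brings it into $\omega$.

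Linearizing around a non-trivial trajectory is the idea of Coron's return method \cite{Co}. Here it gives exact controllability near one trajectory. To bring large data near this trajectory, we compose fast controls in the spirit of Agrachev and Sarychev \cite{AS}. In this step we conjugate a short free evolution by a large shear. This adapts a device from the bilinear control of Schr\"odinger equations, due to Duca and Nersesyan \cite{DN} and used by Beauchard and Pozzoli \cite{BP} to generate diffeomorphisms.

Section 2 rewrites the control system and collects the classical results we use. In Section 3 we construct the reference trajectory and prove an observability inequality along it. Section 4 deduces local controllability near this trajectory. Section 5 treats large data and completes the proof of Theorem \ref{main}. Theorem \ref{negative} is proved in Section 6.

\section{Notations and Preliminaries}

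We fix $\sigma\ne0$ and $s>2$. The norm and the inner product of $L^2(\T^2)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We put $\Lambda=(1-\Delta)^{1/2}$, $\|u\|_s=\|\Lambda^su\|$ and $Pu=u-\langle u\rangle$. Fourier coefficients are written $\widehat u(\nu)$, with $\nu=(k,l)\in\Z^2$, and we abbreviate $L^p((0,T);H^s)$ by $L^pH^s$. The operator
$$L=\partial_x^3+\sigma\partial_x^{-1}\partial_y^2$$
is skew-adjoint on $L_0^2$. It is the Fourier multiplier $-i\lambda(\nu)$, where
$$\lambda(k,l)=k^3-\sigma l^2/k.$$

\subsection{The control system}
In Sections 2 to 5 we assume, after a translation, that $\ov J\times\ov J\subset\omega$, where
$$J=(-2a,2a),\qquad J'=(-a,a),\qquad 0<a<1.$$
Fix $\chi\in C_c^\infty(J\times J)$ equal to $1$ on $J'\times J'$. Fix an even function $\rho\in C_c^\infty(J)$ with $\int\rho=2\pi$, and let $\theta(x)=\partial_x^{-1}(\rho-1)$. The available shear profiles form the space
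$$\mathcal M=\Big\{M\in C^\infty(\T):\ \int_\T M=0,\ \supp M''\subset J\Big\}.$$

A \emph{control} on $[0,T]$ is a pair $(m,g)$ with the following properties. The function $m(t,y)$ is smooth, vanishes for $t$ near $0$ and $T$, and $m(t,\cdot)\in\mathcal M$ for all $t$. The function $g\in L^2H^s$ is supported in $[0,T]\times\ov J\times\ov J$. We say that $v_0$ \emph{can be steered to} $v_1$ in time $T$ if, for some control, the equation
\begin{equation}\label{system}
\partial_tv+Lv+m\partial_xv+v\partial_xv=\sigma\theta\,\partial_y^2m+Pg
\end{equation}
has a solution $v\in C([0,T];H_0^s)$ with $v(0)=v_0$ and $v(T)=v_1$.

Applying $\partial_x$ to \eqref{system}, we see that $u=m+v$ solves \eqref{control} with
$$f=\sigma\rho(x)\partial_y^2m+\partial_xg,$$
and this source has the regularity and the support required in Theorem \ref{main}. It therefore suffices to steer $u_0$ to $u_1$ in time $T$. Controls can be concatenated. Moreover, since $\theta$ is odd and $J$ is symmetric, the map
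\begin{equation}\label{reversal}
v(t,x,y)\longmapsto v(T-t,-x,y)
\end{equation}
preserves the set of controlled trajectories of \eqref{system}.

\subsection{Cauchy theory}
We use the Kato-Ponce estimate \cite{KaPo} in the form
\begin{equation}\label{KatoPonce}
\|[\Lambda^s,w]\nabla z\|\le C\|w\|_s\|z\|_s.
\end{equation}
The operator $L$ commutes with $\Lambda^s$ and with Friedrichs mollifiers, and it disappears from energy identities. The usual theory of symmetric hyperbolic equations (see \cite[Chapter 16]{Tay} and \cite{IN}) thus gives the next two statements.

\begin{proposition}\label{linearCauchy}
Let $c\in L^\infty W^{1,\infty}$ be real, let $B(t)$ be a bounded measurable family of operators on $L^2$, and let $F\in L^1L_0^2$. For any $t_0\in[0,T]$ and any datum $Z(t_0)\in L_0^2$, the equation
$$\partial_tZ+LZ+P(c\,\partial_xZ+BZ)=F$$
has a unique solution in $L^\infty L_0^2$. It belongs to $C([0,T];L_0^2)$, and
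$$\|Z\|_{L^\infty L^2}\le e^{KT}\big(\|Z(t_0)\|+\|F\|_{L^1L^2}\big),\qquad K=\|\partial_xc\|_{L^\infty}+\sup_t\|B(t)\|.$$
\end{proposition}

\begin{proposition}\label{nonlinearCauchy}
Let $X=c_1\partial_x+c_2\partial_y+c_3$, where the $c_i(t,y)$ are real and smooth on $[0,T]\times\T$. Let $0\le\epsilon\le1$ and $F\in L^1H_0^s$. For any datum $w(0)\in H_0^s$, the equation
\begin{equation}\label{general}
\partial_tw+Xw+\epsilon(Lw+w\partial_xw)=F
\end{equation}
has a unique maximal solution, continuous with values in $H_0^s$. It extends as long as $\|\nabla w\|_{L^\infty}$ stays bounded, and up to time $T$ if $\epsilon=0$. It is smooth if $w(0)$ and $F$ are smooth.
\end{proposition}

The uniqueness in Theorem \ref{main} follows at once. Indeed, $m=\langle u\rangle$ is determined by $\sigma\partial_y^2m=\langle f\rangle$ and $\int m=0$. The difference $z$ of two solutions $u,\tilde u$ thus lies in $H_0^s$ and solves $\partial_tz+Lz+\frac12\partial_x((u+\tilde u)z)=0$. It vanishes by Proposition \ref{linearCauchy}.

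\subsection{Two classical tools}
The first is a global form of Holmgren's theorem.

\begin{proposition}[{\cite[Theorem 8.6.8]{Ho}}]\label{Holmgren}
Let $\Omega_1\subset\Omega_2$ be open convex subsets of $\R^d$, and consider a differential operator with constant coefficients. Assume that every characteristic hyperplane which meets $\Omega_2$ also meets $\Omega_1$. Then a distribution on $\Omega_2$ which is annihilated by the operator and vanishes on $\Omega_1$ is zero.
\end{proposition}

The second is the microlocal defect measure of G\'erard \cite{Ge} and Tartar \cite{Tar}, with time as a parameter. Let $(\xi,\eta)$ be the variables dual to $(x,y)$. A symbol which is even and homogeneous of degree $0$ in $(\xi,\eta)$ is a function of the slope $p=\eta/\xi$, which ranges over the projective line $\PP=\R\cup\{\infty\}$. For $q\in C^\infty(\PP)$, we denote by $q(D)$ the Fourier multiplier $q(l/k)$, set equal to $0$ at $\nu=0$.

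\begin{proposition}\label{defect}
Let $(\varphi_n)$ be bounded in $L^\infty L^2$ and tend to $0$ in $L^2H^{-1}$. There are a subsequence and a finite non-negative measure $\mu$ on $(0,T)\times\T^2\times\PP$ such that
$$\int_0^T(A(t)\varphi_n,\varphi_n)\,dt\longrightarrow\int\mathfrak a\,d\mu$$
for every smooth family $A(t)$, compactly supported in $(0,T)$, of classical pseudo-differential operators of order $0$ with even principal symbol $\mathfrak a(t,x,y,p)$.
\end{proposition}

\section{Linear controllability along a shear flow}

\subsection{The reference trajectory}
Fix an odd function $M_0\in C^\infty(\T)$ such that
\begin{equation}\label{M0}
M_0(y)=y\ \text{ near }0,\qquad M_0>0\ \text{ on }(0,\pi),\qquad M_0(y)=\pi-y\ \text{ on }[a,2\pi-a].
\end{equation}
Then $M_0\in\mathcal M$, $M_0'=-1$ outside $J'$, and $M_0''$ vanishes near the zeros of $M_0$.

\begin{lemma}\label{reference}
For every sufficiently small $T_0>0$ there are a control $(m,0)$ on $[0,T_0]$ and a smooth solution $v_*$ of \eqref{system} on $[0,T_0]$ such that:
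\begin{enumerate}
\item[(a)] $m=0$ and $v_*=0$ for $0\le t\le T_0/2$;
\item[(b)] every solution in $\T\times\R$ of
\begin{equation}\label{rays}
\dot y=2\sigma p,\qquad \dot p=-\partial_ym(t,y)
\end{equation}
satisfies $y(t)\in J'$ for some $t\in(0,T_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\epsilon=T_0\le1$. Choose $\beta\in C_c^\infty(\frac12,1)$ with $\sigma\int(1-\tau)\beta(\tau)d\tau=2\pi$, and put
$$m(t,y)=\epsilon^{-2}\beta(t/\epsilon)M_0(y).$$
Suppose that a solution of \eqref{rays} avoids $J'$. Then $y(t)$ lifts to $[a,2\pi-a]$ and $\ddot y=2\sigma\epsilon^{-2}\beta(t/\epsilon)$. This gives $y(0)-2y(\epsilon/2)+y(\epsilon)=4\pi$, which is impossible in an interval shorter than $2\pi$. Hence (b) holds.

Let $v_*$ be the maximal solution of \eqref{system} with $g=0$ and $v_*(0)=0$. It is smooth and satisfies (a). We must show that it lives up to time $\epsilon$, although the source has size $\epsilon^{-2}$. The function
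$$v_\sharp=\sigma\frac{M_0''(y)}{M_0(y)}\,\partial_x^{-1}\theta(x)$$
is smooth, does not depend on $\epsilon$, and satisfies $m\partial_xv_\sharp=\sigma\theta\partial_y^2m$. Thus $z=v_*-v_\sharp$ solves
$$\partial_tz+Lz+m\partial_xz+\partial_x(v_\sharp z)+z\partial_xz=-Lv_\sharp-v_\sharp\partial_xv_\sharp,\qquad z(0)=-v_\sharp.$$
Let $W(\nu)=(1+k^2+\epsilon^2l^2)^{1/2}$ and $E(t)=\|W(D)^3z(t)\|$. Uniformly in $\epsilon$,
\begin{align*}
|W(k,l)^3-W(k,l')^3|\,|k|&\le C\epsilon|l-l'|^3W(k,l')^3,\\
|W(\nu)^3-W(\nu')^3|\,|k'|&\le CW(\nu-\nu')W(\nu')^3+CW(\nu-\nu')^3W(\nu').
\end{align*}
Moreover $\sum W|\widehat z|\le C\epsilon^{-1/2}E$, because $\sum W^{-4}\le C/\epsilon$. The first inequality bounds the commutator of $W(D)^3$ with $m\partial_x$, and the second bounds its commutators with $z\partial_x$ and $v_\sharp\partial_x$. The energy estimate reads
$$E'\le C\big(\epsilon^{-1}E+\epsilon^{-1/2}E^2+1\big),\qquad E(0)\le C.$$
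In the variable $\tau=t/\epsilon$ this gives $dE/d\tau\le C(E+\epsilon^{1/2}E^2+1)$. For small $\epsilon$, $E$ stays bounded for $\tau\le1$, and Proposition \ref{nonlinearCauchy} concludes the proof.
\end{proof}

Until the end of Section 4 we fix such a trajectory, on which all constants may depend, and we put $u_*=m+v_*$. Note that $\langle u_*\rangle=m$. Because the problem is quasilinear, we must control the whole family of equations
\begin{equation}\label{linearized}
\partial_tz+Lz+\partial_x(u_*z)+P(w\partial_xz)=P(\chi\Lambda^{-s}h),
\end{equation}
where $w$ is real and small in $L^\infty H^s$, and $h\in L^2L^2$. The function $Z=\Lambda^sz$ solves
\begin{equation}\label{conjugated}
\partial_tZ+LZ+P\big((u_*+w)\partial_xZ+(B_*+B_w)Z\big)=P\Lambda^s\chi\Lambda^{-s}h,
\end{equation}
where
$$B_*Z=\Lambda^s\partial_x(u_*\Lambda^{-s}Z)-u_*\partial_xZ,\qquad B_w=[\Lambda^s,w]\partial_x\Lambda^{-s}.$$
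By \eqref{KatoPonce}, $\|B_w\|_{L^2\to L^2}\le C\|w\|_s$. The operator $B_*$ vanishes for $t\le T_0/2$. It is a classical pseudo-differential operator of order $0$, with real and even principal symbol
$$b_*=\partial_xu_*+s\,\frac{\partial_xu_*+p\,\partial_yu_*}{1+p^2}.$$
Proposition \ref{linearCauchy} applies to \eqref{conjugated} and to the adjoint equation
\begin{equation}\label{adjoint}
\partial_t\varphi+L\varphi+\partial_x\big((u_*+w)\varphi\big)-P(B_*+B_w)^*\varphi=0.
\end{equation}

\subsection{Observability inequality}

\begin{proposition}\label{observability}
There exist $\delta,C>0$ such that, if $\|w\|_{L^\infty H^s}\le\delta$, every solution $\varphi\in C([0,T_0];L_0^2)$ of \eqref{adjoint} satisfies
\begin{equation}\label{obs}
\|\varphi(T_0)\|^2\le C\int_0^{T_0}\|\Lambda^{-s}\chi\Lambda^s\varphi(t)\|^2dt.
\end{equation}
\end{proposition}

We first propagate the observation horizontally, from $J'\times J'$ to $\T\times J'$, and then vertically, along \eqref{rays}. The horizontal group velocity is $-(3k^2+\sigma l^2/k^2)$. For KP-I it vanishes on the critical parabolas $|l|=\gamma k^2$, where $\gamma=(3/|\sigma|)^{1/2}$. This difficulty already appears in \cite{Sun}. We therefore treat separately the frequencies in
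$$\mathcal R_c=\{(k,l)\in\Z^2:\ k\neq0,\ c^{-1}\gamma k^2\le|l|\le c\gamma k^2\},\qquad c=2,3.$$
The splitting is unnecessary for KP-II, but the arguments are valid for both signs. They rest on the following identity, where $\kappa=(j,j')\in\Z^2$ and $k\ne0,-j$:
\begin{equation}\label{difference}
\lambda(\nu+\kappa)-\lambda(\nu)=j\,\frac{3k^2(k+j)^2+\sigma l^2}{k(k+j)}+j^3-\sigma\,\frac{2lj'+j'^2}{k+j}.
\end{equation}

\subsubsection{\bf Frequencies far from the critical parabolas}

\begin{lemma}\label{decorrelation}
Let $\kappa=(j,j')$ with $j\ne0$. There is a constant $C_\kappa$, independent of $T$, with the following property. If $\varphi\in C([0,T];L_0^2)$ solves $(\partial_t+L)\varphi=\partial_xr$, if $\beta\in W^{1,1}(0,T)$ and if $R\ge C_\kappa$, then
\begin{multline*}
\sum_{\nu\notin\mathcal R_2,\ |\nu|\ge R}\Big|\int_0^T\beta(t)\,\widehat\varphi(t,\nu+\kappa)\ov{\widehat\varphi(t,\nu)}\,dt\Big|\\
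\le C_\kappa R^{-1/2}\big(\|\beta\|_{L^\infty}+\|\beta'\|_{L^1}\big)\big(\|\varphi\|_{L^\infty L^2}+\|r\|_{L^1L^2}\big)^2.
\end{multline*}
\end{lemma}

\begin{proof}
Only the terms with $k\ne0,-j$ contribute, and for them $|k+j|$ is comparable to $|k|$. Put $n_\nu=(k^2+l^2/k^2)^{1/2}$, so that $n_\nu\ge|k|$ and $n_\nu^2\ge c|\nu|$. Outside $\mathcal R_2$ we have $|3k^4+\sigma l^2|\ge c(k^4+l^2)$. On the other hand,
$$|k^2(k+j)^2-k^4|\le C|k|^3\le C(k^4+l^2)^{3/4}.$$
For large $|\nu|$, the first term on the right of \eqref{difference} thus has modulus at least $cn_\nu^2$. The other two are $O(n_\nu)$. Hence $\Omega_\nu=\lambda(\nu+\kappa)-\lambda(\nu)$ satisfies $|\Omega_\nu|\ge cn_\nu^2\ge cR^{1/2}|k|$ when $R$ is large.

The product $\pi_\nu=\widehat\varphi(\nu+\kappa)\ov{\widehat\varphi(\nu)}$ satisfies
$$i\Omega_\nu\pi_\nu=\partial_t\pi_\nu-i(k+j)\,\widehat r(\nu+\kappa)\ov{\widehat\varphi(\nu)}+ik\,\widehat\varphi(\nu+\kappa)\ov{\widehat r(\nu)}.$$
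We multiply by $\beta/\Omega_\nu$, integrate the first term by parts in time, and sum over $\nu$ with the Cauchy-Schwarz inequality.
\end{proof}

\subsubsection{\bf Frequencies near the critical parabolas}

\begin{lemma}\label{critical}
There is $C>0$ with the following property. If $\psi\in L^2(\R\times\T^2)$ has its spatial frequencies in $\mathcal R_3$ and solves $(\partial_t+L)\psi=\partial_xr$, then
$$\|\psi\|_{L^2(\R\times\T^2)}\le C\|r\|_{L^2(\R\times\T^2)}+C\|\chi\psi\|_{L^2(\R\times\T^2)}.$$
\end{lemma}

\begin{proof}
Let $c_0=|\sigma|\gamma/4$. For $\tau\in\R$, define
$$\Sigma_\tau=\{\nu\in\mathcal R_3:\ |\lambda(\nu)-\tau|\le c_0|k|\}.$$

\emph{Step 1. For each $\kappa\ne0$, the number of $\nu$ such that $\nu,\nu+\kappa\in\Sigma_\tau$ is bounded independently of $\tau$.}
If $(k,l)$ and $(k,l')$ are distinct points of $\mathcal R_3$ with $ll'>0$, then
$$|\lambda(k,l)-\lambda(k,l')|\ge|\sigma|\,|l+l'|/|k|\ge\tfrac23|\sigma|\gamma|k|>2c_0|k|.$$
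So for each $k$, the set $\Sigma_\tau$ contains at most one point with $l>0$ and one with $l<0$.

Let $\nu,\nu+\kappa\in\Sigma_\tau$. If $j=0$, then $l$ and $l+j'$ have opposite signs. Hence $|l|\le|j'|$, which leaves finitely many $\nu\in\mathcal R_3$. If $j\neq0$, then \eqref{difference} and $|l|\le3\gamma k^2$ give
$$\lambda(\nu+\kappa)-\lambda(\nu)=j(3k^2+\sigma l^2/k^2)+O_\kappa(|k|).$$
The left hand side is $O_\kappa(|k|)$, and therefore so is $3k^2+\sigma l^2/k^2$. Since
$$\lambda(\nu)=4k^3-k(3k^2+\sigma l^2/k^2),$$
we find $\tau=4k^3+O_\kappa(k^2)$. Write $\tau=4k_\tau^3$. As $|k^3-k_\tau^3|\ge\frac34k^2|k-k_\tau|$, it follows that $|k-k_\tau|\le C_\kappa$. This proves the claim.

\emph{Step 2. Uniformly in $\tau$, every $\phi\in L^2(\T^2)$ with frequencies in $\Sigma_\tau$ satisfies $\|\phi\|\le C\|\chi\phi\|$.}
Let $D_b$ be the disc of radius $b$ centered at the origin. Take a non-zero $\zeta\in C_c^\infty(D_{a/2})$ with $\zeta\geq0$, and choose $N$ such that $\sum_{|\kappa|>N}|\widehat\zeta(\kappa)|\le\frac12\widehat\zeta(0)$. If the frequencies of $\phi$ are at mutual distances greater than $N$, then $\int\zeta|\phi|^2\ge\frac12\widehat\zeta(0)\|\phi\|^2$. By Step 1, $\Sigma_\tau$ has this separation property after the removal of at most $K$ points, where $K\ge1$ does not depend on $\tau$.

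We put these points back one at a time by Haraux's argument \cite{Ha}. Assume that $\|\phi\|\le C\|\phi\|_{L^2(D_b)}$ for frequencies in a set $\Sigma$, where $a/2\le b\le a-a/(2K)$. Let $\phi$ have frequencies in $\Sigma\cup\{\nu_0\}$, and let $\phi_1$ be $\phi$ without its mode $\nu_0$. Fix a smooth probability density $\varpi$ supported in $D_{a/(2K)}$, and put
$$\phi_2=\phi-\int\varpi(Y)e^{i\nu_0\cdot Y}\phi(\cdot-Y)\,dY.$$
The corresponding multiplier is $1-\int\varpi(Y)e^{-i(\nu-\nu_0)\cdot Y}dY$. It vanishes at $\nu_0$ and nowhere else, and it tends to $1$ at infinity. On $\Z^2\setminus\{\nu_0\}$ its modulus is thus bounded below, independently of $\nu_0$. Hence
$$\|\phi_1\|\le C\|\phi_2\|\le C\|\phi_2\|_{L^2(D_b)}\le C\|\phi\|_{L^2(D_{b+a/(2K)})}.$$
Also $|\widehat\phi(\nu_0)|\le C(\|\phi\|_{L^2(D_b)}+\|\phi_1\|)$. After at most $K$ such steps we obtain $\|\phi\|\le C\|\phi\|_{L^2(D_a)}$ for frequencies in $\Sigma_\tau$, and $\chi=1$ on $D_a$.

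\emph{Step 3.} As in \cite{BZ}, we take the Fourier transform in time, denoted by a tilde. Write $\tilde\psi(\tau)=\phi_\tau+\phi_\tau'$, where $\phi_\tau$ collects the frequencies in $\Sigma_\tau$. The equation gives $\|\phi'_\tau\|\le c_0^{-1}\|\tilde r(\tau)\|$. Step 2 gives $\|\phi_\tau\|\le C\|\chi\tilde\psi(\tau)\|+C\|\phi_\tau'\|$. We conclude by Plancherel's theorem.
\end{proof}

\subsubsection{\bf Propagation of the defect measure}

\begin{proof}[Proof of Proposition \ref{observability}]
We use a compactness-uniqueness argument, as in \cite{BLR}. If the statement fails, there are $w_n\to0$ in $L^\infty H^s$ and corresponding solutions $\varphi_n$ of \eqref{adjoint} such that
$$\|\varphi_n(T_0)\|=1,\qquad\Lambda^{-s}\chi\Lambda^s\varphi_n\to0\ \text{ in }L^2L^2.$$
By Proposition \ref{linearCauchy},
\begin{equation}\label{mass}
C^{-1}\le\|\varphi_n(t)\|\le C,\qquad 0\le t\le T_0.
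\end{equation}
We have $(\partial_t+L)\varphi_n=\partial_xr_n$, where
$$r_n=-(u_*+w_n)\varphi_n+\partial_x^{-1}P(B_*+B_{w_n})^*\varphi_n.$$
The sequence $r_n$ is bounded in $L^\infty L^2$ and tends to $0$ in $L^\infty((0,T_0/2);L^2)$.

\emph{Step 1. The weak limit is zero.}
Since $\partial_t\varphi_n$ is bounded in $L^\infty H^{-3}$, a subsequence converges in $C([0,T_0];H^{-1})$. Its limit $\varphi\in L^\infty L_0^2$ solves \eqref{adjoint} with $w=0$, and $\chi\Lambda^s\varphi=0$. On $I=(0,T_0/2)$, the distribution $\Psi=\Lambda^s\varphi$ solves
$$(\partial_x\partial_t+\partial_x^4+\sigma\partial_y^2)\Psi=0$$
and vanishes on $I\times J'\times J'$. The characteristic hyperplanes of this operator contain the $x$ direction. By Proposition \ref{Holmgren}, $\Psi$ vanishes on $I\times\T\times J'$.

The $k$-th Fourier coefficient of $\Psi$ in $x$ then vanishes on $I\times J'$. It is annihilated by $ik\partial_t+k^4+\sigma\partial_y^2$, whose characteristic lines are $t=\mathrm{const}$. By Proposition \ref{Holmgren} again, $\Psi=0$ for $t\in I$. Proposition \ref{linearCauchy} now gives $\varphi=0$ on $[0,T_0]$.

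It follows that $\mathcal C\varphi_n\to0$ in $L^2L^2$ for every compact operator $\mathcal C$ on $L^2$. Since $\Lambda^{-s}\chi\Lambda^s-\chi$ is compact, $\chi\varphi_n\to0$ in $L^2L^2$. Let $\mu$ be the measure given by Proposition \ref{defect}. It vanishes on $\{(x,y)\in J'\times J'\}$.

\emph{Step 2. The critical frequencies carry no mass for $t\in I$.}
Let $\Theta$ be the multiplier $\vartheta(|l|/\gamma k^2)$, set equal to $0$ for $k=0$, where $\vartheta\in C_c^\infty(\frac13,3)$ equals $1$ on $[\frac12,2]$. In $\mathcal R_3$ we have $|k|\to\infty$ as $|\nu|\to\infty$. Hence $\partial_x^{-1}\Theta$ is compact. For the same reason $\Theta(\nu+\kappa)-\Theta(\nu)\to0$ as $|\nu|\to\infty$, for each fixed $\kappa$. Expanding $\chi$ in Fourier series, we see that $[\Theta,\chi]$ is compact too.

For $\beta\in C_c^\infty(I)$, the functions $\psi_n=\beta\Theta\varphi_n$ satisfy
$$(\partial_t+L)\psi_n=\partial_x\big(\beta\Theta r_n+\beta'\partial_x^{-1}\Theta\varphi_n\big),\qquad\chi\psi_n=\beta\Theta\chi\varphi_n-\beta[\Theta,\chi]\varphi_n.$$
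By Lemma \ref{critical}, $\psi_n\to0$ in $L^2L^2$.

\emph{Step 3. Horizontal propagation.}
Let $\kappa=(j,j')$ with $j\ne0$, $\beta\in C_c^\infty(0,T_0)$ and $q\in C^\infty(\PP)$. Viewing $q$ as a function of the frequency, we have
$$\int\beta e^{-i(jx+j'y)}q\,d\mu=4\pi^2\lim_{n\to\infty}\sum_\nu q(\nu+\kappa)\int\beta\,\widehat\varphi_n(\nu+\kappa)\ov{\widehat\varphi_n(\nu)}\,dt.$$
The terms with $|\nu|<R$ tend to $0$ by Step 1. Those with $|\nu|\ge R$ and $\nu\notin\mathcal R_2$ contribute $O(R^{-1/2})$ by Lemma \ref{decorrelation}. There remain the terms with $|\nu|\geq R$ and $\nu\in\mathcal R_2$. If $q\in C_c^\infty(\R)$, they vanish for large $R$. If $\supp\beta\subset I$, their sum tends to $0$ by Step 2. In both cases the integral is zero.

Thus $\mu$ is invariant under translations in $x$ on the open set
$$\mathcal O=\{p\ne\infty\}\cup\{t\in I\}.$$
In particular,
\begin{equation}\label{strip}
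\mu=0\quad\text{on }\mathcal O\cap\{y\in J'\}.
\end{equation}

\emph{Step 4. Vertical propagation.}
Let $A=\beta(t)\alpha(y)q(D)$, where $\beta\in C_c^\infty(0,T_0)$, $\alpha\in C^\infty(\T)$, $q\in C^\infty(\PP)$ and $q(\infty)=0$. Its symbol is $\mathfrak a=\beta\alpha q$, and $A=PA=AP$. Put $c_n=u_*+w_n$ and $B_n=B_*+B_{w_n}$. Integrating the derivative of $(A\varphi_n,\varphi_n)$, we obtain
\begin{equation}\label{commutator}
\int_0^{T_0}\Big(\big(\partial_tA+[L,A]+[c_n\partial_x,A]-A\,(\partial_xc_n)+AB_n^*+B_nA\big)\varphi_n,\varphi_n\Big)dt=0.
\end{equation}
We check below that the commutators are bounded on $L_0^2$, so this identity is justified by Friedrichs mollifiers.

First,
$$[L,A]=2\sigma\beta\alpha'\,\partial_x^{-1}\partial_yq(D)+\sigma\beta\alpha''\,\partial_x^{-1}q(D).$$
Since $q(\infty)=0$, the function $pq(p)$ is smooth on $\PP$. The first term is thus of order $0$, with symbol $2\sigma p\,\partial_y\mathfrak a$, and the second term is compact. Next, $[u_*\partial_x,A]$ is of order $0$, with principal symbol $(p\,\partial_xu_*-\partial_yu_*)\partial_p\mathfrak a$. Finally, homogeneity gives $|q(\nu)-q(\nu')||\nu'|\le C|\nu-\nu'|$, whence
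$$\|[w_n\partial_x,A]\|_{L^2\to L^2}\le C\sum_\nu|\nu||\widehat w_n(\nu)|\le C\|w_n\|_s.$$
All the terms of \eqref{commutator} which contain $w_n$ therefore tend to $0$, and in the limit
\begin{equation}\label{transport}
\int\big(\partial_t\mathfrak a+2\sigma p\,\partial_y\mathfrak a+(p\,\partial_xu_*-\partial_yu_*)\partial_p\mathfrak a+(2b_*-\partial_xu_*)\mathfrak a\big)\,d\mu=0.
\end{equation}

Take first $q\in C_c^\infty(\R)$. By Step 3 we may replace the coefficients in \eqref{transport} by their horizontal means. Let $\mu'$ be the marginal in $(t,y,p)$ of the restriction of $\mu$ to $\{p\neq\infty\}$. Since $\langle u_*\rangle=m$, we get
$$\int\big(\partial_t+2\sigma p\,\partial_y-\partial_ym\,\partial_p+2\langle b_*\rangle\big)\mathfrak a\,d\mu'=0.$$
By density this holds for all $\mathfrak a\in C_c^\infty((0,T_0)\times\T\times\R)$. It is a linear transport equation with smooth coefficients, so the support of $\mu'$ is a union of trajectories of \eqref{rays}, defined on all of $(0,T_0)$. By Lemma \ref{reference}(b) and \eqref{strip}, this support is empty. Thus $\mu$ is carried by $\{p=\infty\}$.

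Now take $q(p)=p/(1+p^2)$, $\alpha=M_0$ and $\beta\in C_c^\infty(I)$. On the support of $\beta$ we have $u_*=b_*=0$. At $p=\infty$ we have $q=0$ and $pq=1$. So \eqref{transport} reduces to $\int\beta M_0'\,d\mu=0$. By \eqref{strip} and \eqref{M0} this means $\int\beta\,d\mu=0$, that is,
$$\int\beta(t)\|\varphi_n(t)\|^2dt\longrightarrow0.$$
For $\beta\ge0$ non-zero, this contradicts \eqref{mass}.
\end{proof}

For solutions of \eqref{conjugated} and \eqref{adjoint} we have
$$(Z(T_0),\varphi(T_0))-(Z(0),\varphi(0))=\int_0^{T_0}(h,\Lambda^{-s}\chi\Lambda^s\varphi)\,dt.$$
Thus \eqref{obs} says that the adjoint of the map $h\mapsto Z(T_0)$, with $Z(0)=0$, is bounded below. This map is then onto $L_0^2$, with a right inverse bounded uniformly in $w$. Returning to $z$, we obtain the result of this section.

\begin{proposition}\label{linearcontrol}
There exist $\delta,C_1>0$ such that, if $\|w\|_{L^\infty H^s}\le\delta$ and $z_0,z_1\in H_0^s$, there is $h$ with
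\begin{equation}\label{cost}
\|h\|_{L^2L^2}\le C_1(\|z_0\|_s+\|z_1\|_s)
\end{equation}
for which the solution $z\in C([0,T_0];H_0^s)$ of \eqref{linearized} with $z(0)=z_0$ satisfies $z(T_0)=z_1$.
\end{proposition}

\section{Local controllability near the reference trajectory}

\begin{proposition}\label{local}
There is $\delta_0>0$ such that, if $z_0,z_1\in H_0^s$ and $\|z_0\|_s,\|z_1\|_s\le\delta_0$, then $z_0$ can be steered to $v_*(T_0)+z_1$ in time $T_0$.
\end{proposition}

\begin{proof}
We use the Kakutani-Fan theorem \cite{Fan}, as is done in \cite{FPZ} for the heat equation. It states that a set-valued map of a non-empty compact convex subset of a Banach space into itself has a fixed point if its values are non-empty and convex and its graph is closed. Let
$$\mathcal K=\big\{w\in C([0,T_0];L_0^2):\ \|w\|_{L^\infty H^s}\le\delta,\ \|\partial_tw\|_{L^2H^{-1}}\le1\big\}.$$
This set is convex, and it is compact in $C([0,T_0];L_0^2)$ by Ascoli's theorem. For $w\in\mathcal K$, let $\Gamma(w)$ be the set of all $z\in C([0,T_0];H_0^s)$ with $z(0)=z_0$ and $z(T_0)=z_1$ which solve \eqref{linearized} for some $h$ satisfying \eqref{cost}.

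The set $\Gamma(w)$ is convex, and it is non-empty by Proposition \ref{linearcontrol}. Since $s-3>-1$, Proposition \ref{linearCauchy} and the equation give
$$\|z\|_{L^\infty H^s}+\|\partial_tz\|_{L^2H^{-1}}\le C\delta_0,\qquad z\in\Gamma(w).$$
Hence $\Gamma(w)\subset\mathcal K$ when $\delta_0$ is small.

Suppose that $w_n\to w$ and $z_n\to z$ in $\mathcal K$, where $z_n\in\Gamma(w_n)$ has control $h_n$. A subsequence of $h_n$ converges weakly to some $h$ satisfying \eqref{cost}. By interpolation, $w_n$ and $z_n$ converge in $C([0,T_0];H^2)$. So $z$ solves \eqref{linearized} and has the prescribed end points. Proposition \ref{linearCauchy}, applied to $\Lambda^sz\in L^\infty L_0^2$, shows that $z\in C([0,T_0];H_0^s)$. Thus $z\in\Gamma(w)$, and the graph is closed.

Let $z\in\Gamma(z)$ be a fixed point. Since $P(z\partial_xz)=z\partial_xz$, the function $v=v_*+z$ solves \eqref{system} with the control $(m,\chi\Lambda^{-s}h)$.
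\end{proof}

\section{Global controllability of the nonlinear equation}

It remains to approach the two ends of the reference trajectory from arbitrary states.

\begin{proposition}\label{approximate}
Let $v_0,v_1\in H_0^s$ and $\eta>0$. Then $v_0$ can be steered, in a time less than $\eta$, to a state $v$ with $\|v-v_1\|_s<\eta$.
\end{proposition}

Following the scheme of \cite{BP}, we call a continuous map $\mathcal F:H_0^s\to H_0^s$ \emph{attainable} if, for every $\eta>0$, every $v_0\in H_0^s$ can be steered in a time less than $\eta$ to within distance $\eta$ of $\mathcal F(v_0)$. By continuity and concatenation, a composition of attainable maps is attainable. Put $\mathcal T_\phi v=v+\phi$. By density, it suffices to prove that $\mathcal T_\phi$ is attainable for every smooth $\phi$ with $\langle\phi\rangle=0$.

\subsection{Fast controls}

\begin{lemma}\label{limit}
Consider \eqref{general} on $[0,1]$, with $X$ and $F$ smooth and independent of $\epsilon$. Let $w^\epsilon$ be its solutions for data such that $w^\epsilon(0)\to w^0(0)$ in $H_0^s$ as $\epsilon\to0$. Then $w^\epsilon$ exists on $[0,1]$ for small $\epsilon$, and $w^\epsilon\to w^0$ in $C([0,1];H^s)$.
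\end{lemma}

\begin{proof}
Let $0<\eta<1$. Let $\tilde w$ be a smooth solution of the equation with $\epsilon=0$ such that $\|\tilde w(0)-w^0(0)\|_s<\eta$. The difference $z=w^\epsilon-\tilde w$ solves
$$\partial_tz+Xz+\epsilon\big(Lz+z\partial_xz+\partial_x(\tilde wz)\big)=-\epsilon(L\tilde w+\tilde w\partial_x\tilde w).$$
By \eqref{KatoPonce},
$$\frac d{dt}\|z\|_s\le C_X\|z\|_s+\epsilon C_{\tilde w}(1+\|z\|_s^2),$$
where $C_X$ does not depend on $\tilde w$. For all small $\epsilon\ge0$, the solution thus exists on $[0,1]$ and $\|z\|_s\le2e^{C_X}\eta$. Hence $\|w^\epsilon-w^0\|_s\le4e^{C_X}\eta$ for small $\epsilon$.
\end{proof}

For $M\in C^\infty(\T)$ define the shear
$$S_Mv(x,y)=v(x-M(y),y).$$
It is bounded on $H_0^s$, and it commutes with $P$ and $\partial_x^{-1}$.

\begin{lemma}\label{shears}
The following maps are attainable:
\begin{enumerate}
\item[(a)] $\mathcal T_\phi$, for $\phi\in C_c^\infty(\T\times J)$ with $\langle\phi\rangle=0$;
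\item[(b)] $S_M$, for $M\in\mathcal M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M\in\mathcal M$, $G\in C_c^\infty(J\times J)$, and let $\beta\in C_c^\infty(0,1)$ have integral $1$. On $[0,\epsilon]$ we use the control
$$(m,g)=\epsilon^{-1}\beta(t/\epsilon)\,(M,G).$$
Then $w(\tau)=v(\epsilon\tau)$ solves
$$\partial_\tau w+\beta M\partial_xw+\epsilon(Lw+w\partial_xw)=\beta(\sigma M''\theta+PG),$$
and Lemma \ref{limit} applies. Taking $M=0$, we find that $\mathcal T_{PG}$ is attainable. Taking $G=0$, we find that the time one map $K_M$ of the equation $\partial_\tau w+M\partial_xw=\sigma M''\theta$ is attainable. Explicitly,
$$K_Mv=S_Mv+\phi_M,\qquad\phi_M(x,y)=\sigma M''(y)\int_0^1\theta(x-\tau M(y))\,d\tau.$$
Since $K_{-M}=K_M^{-1}$, the map $\mathcal T_{S_MPG}=K_M\mathcal T_{PG}K_{-M}$ is attainable as well.

Let $\phi$ be as in (a). By a partition of unity in $x$, it is a finite sum of functions $G_i(x-x_i,y)$, with $x_i\in\R$ and $G_i\in C_c^\infty(J\times J)$. Choose $M_i\in C_c^\infty(J)$ with zero integral, equal to $x_i$ on the projection of $\supp G_i$ on the $y$ axis. Then $M_i\in\mathcal M$ and $\phi=P\phi=\sum_iS_{M_i}PG_i$. This proves (a). Part (b) follows, because $S_M=\mathcal T_{-\phi_M}K_M$ and (a) applies to $-\phi_M$.
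\end{proof}

\subsection{Vertical displacements}
We call a diffeomorphism $\psi(y)=y+d(y)$ of $\T$ \emph{admissible} if $d\in C^\infty(\T)$ and
$$1+d'>0,\qquad\int_\T d=0,\qquad\supp d'\subset J,\qquad\psi(\supp d')\subset J.$$
Its inverse $y+\tilde d(y)$ is admissible too. Indeed, $\tilde d\circ\psi=-d$, so $\supp\tilde d'=\psi(\supp d')$ and $\int\tilde d=-\int d(1+d')=0$. Define an operator $U_\psi$ on $H_0^s$ by
$$(U_\psi v)(x,\psi(y))=\psi'(y)^{-1/2}\,v(x,y).$$
Then $U_{\psi^{-1}}=U_\psi^{-1}$.

\begin{lemma}\label{vertical}
If $\psi$ is admissible, then $U_\psi$ is attainable.
\end{lemma}

\begin{proof}
For $0\le\tau\le1$ the map $y\mapsto y+\tau d(y)$ is a diffeomorphism of $\T$. The formula $V(\tau,y+\tau d(y))=d(y)$ defines a smooth solution of $\partial_\tau V+V\partial_yV=0$. Let $M$ be the primitive of $-d/(2\sigma)$ with zero integral, and put
$$\Phi(\tau,y)=M(y)+\frac1{4\sigma}\int_0^\tau V(\tau',y)^2\,d\tau'.$$
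Then
$$\partial_y\Phi=-\frac V{2\sigma},\qquad\partial_\tau\Phi=\sigma(\partial_y\Phi)^2.$$
By admissibility, $M\in\mathcal M$ and $\Phi(1,\cdot)=\tilde M+c$, where $\tilde M\in\mathcal M$ and $c\in\R$. We let $\epsilon\to0$ along a sequence such that $c/\epsilon\in2\pi\Z$.

Let $v$ solve the free equation $\partial_tv+Lv+v\partial_xv=0$, and define $w$ by
$$v(\epsilon\tau)=S_{\Phi(\tau)/\epsilon}\,w(\tau).$$
This substitution replaces $\partial_y$ by $\partial_y-\epsilon^{-1}\partial_y\Phi\,\partial_x$, and $\partial_t$ by $\epsilon^{-1}\partial_\tau-\epsilon^{-2}\partial_\tau\Phi\,\partial_x$. The terms of order $\epsilon^{-2}$ cancel by the equation for $\Phi$. The free equation is therefore equivalent to
\begin{equation}\label{wkb}
\partial_\tau w+V\partial_yw+\tfrac12(\partial_yV)w+\epsilon(Lw+w\partial_xw)=0.
\end{equation}
For $\epsilon=0$, the method of characteristics gives $w(1)=U_\psi w(0)$.

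Given $v_0$, we proceed in three stages. By Lemma \ref{shears}, we first steer $v_0$, in a time less than $\epsilon$, to a state $v^\epsilon$ so close to $S_{M/\epsilon}v_0$ that $\|S_{-M/\epsilon}v^\epsilon-v_0\|_s\le\epsilon$. We then apply no control during a time $\epsilon$. By Lemma \ref{limit} applied to \eqref{wkb}, the solution exists during this time when $\epsilon$ is small. It ends at $S_{\tilde M/\epsilon}w^\epsilon(1)$, where $w^\epsilon(1)\to U_\psi v_0$ in $H^s$. Finally, since $S_{-\tilde M/\epsilon}$ is attainable, we steer this state to within distance $\epsilon$ of $w^\epsilon(1)$. The total time can be kept below $3\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approximate}]
Let $M_0$ be as in \eqref{M0}. For $0<b<a$ small enough, $\psi(y)=y+bM_0'(y)$ is admissible. Outside $J'$ it is the rotation by $-b$, so every forward orbit enters $J'$. Hence finitely many of the open sets $\psi^{-n}(J)$, $n\ge0$, cover $\T$.

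Let $\phi$ be smooth with $\langle\phi\rangle=0$. By a partition of unity in $y$, it is a finite sum of functions $\phi_n\in C_c^\infty(\T\times\psi^{-n}(J))$ with $\langle\phi_n\rangle=0$. The function $U_\psi^n\phi_n$ is compactly supported in $\T\times J$ and has zero horizontal mean. By Lemmas \ref{shears} and \ref{vertical},
$$\mathcal T_{\phi_n}=U_{\psi^{-1}}^{\,n}\,\mathcal T_{U_\psi^n\phi_n}\,U_\psi^n$$
is attainable. So is the composition $\mathcal T_\phi$ of these maps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose the reference trajectory of Lemma \ref{reference} with $T_0<T/6$, and let $\delta_0$ be given by Proposition \ref{local}. Let $v_0,v_1\in H_0^s$ be arbitrary.

By Proposition \ref{approximate}, $v_0$ can be steered in a time less than $T/6$ to some $z_0$ with $\|z_0\|_s<\delta_0$. By the same proposition and the symmetry \eqref{reversal}, there is $z_1$ with $\|z_1\|_s<\delta_0$ such that $v_*(T_0)+z_1$ can be steered to $v_1$ in a time less than $T/6$. Proposition \ref{local} joins $z_0$ to $v_*(T_0)+z_1$. Thus any state can be steered to any other in a time less than $T/2$.

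We steer $u_0$ to $0$, stay at $0$ without control, and steer $0$ to $u_1$. The waiting time is chosen so that the total time is $T$. Uniqueness was proved in Section 2.
\end{proof}

\section{Non controllability in the absence of shear}

\begin{proof}[Proof of Theorem \ref{negative}]
We treat case (ii). Case (i) follows from the same argument applied to $v=Pu$, with $Pf$ in place of $f$ and without Step 3. If $\langle f\rangle=0$, then $\langle u\rangle=0$, and $v=u$ solves
\begin{equation}\label{noshear}
\partial_tv+Lv+v\partial_xv=\partial_x^{-1}f.
\end{equation}

\emph{Step 1. Reduction.}
By assumption there is a non-zero real function $\alpha\in C^\infty(\T)$ which vanishes on the projection of $\omega$ on the $y$ axis. For integers $K\ge1$, let $E_K$ be the set of final states of the solutions with
\begin{equation}\label{bounds}
T\le K,\qquad\|v\|_{L^\infty H^s}+\|f\|_{L^2H^{s-1}}\le K.
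\end{equation}
It suffices to show that each $E_K$ is nowhere dense. For integers $N\geq1$, consider the linear forms
$$\ell_N(v)=N^s\big(v,\alpha(y)e^{iNx}\big).$$
Testing with $N^{-s}\alpha(y)\cos Nx$, we see that their norms on $H_0^s$ are bounded below. The closure of $E_K$ thus contains no ball if
\begin{equation}\label{goal}
\lim_{N\to\infty}\ \sup_{E_K}|\ell_N|=0.
\end{equation}
All the estimates below are uniform over the solutions which satisfy \eqref{bounds}.

\emph{Step 2. A localized energy.}
Let $0<\eta<\frac12$. Choose an even function $q\in C_c^\infty(\R^2;[0,1])$, with $q(1,0)=1$, supported in $\{\frac12\le|k|\le2,\ |l|\le\eta|k|\}$. Let $Q$ be the multiplier $Q(\nu)=q(\nu/N)$. Since $\alpha\,\partial_x^{-1}f=0$, the function $z=\alpha v$ solves
$$\partial_tz+Lz+v\partial_xz=\sigma\partial_x^{-1}\big(2\partial_y(\alpha'v)-\alpha''v\big).$$
We have $|\ell_N(v)|\le CN^s\|Qz\|$. The energy identity for $Qz$ gives
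\begin{equation}\label{energy}
|\ell_N(v(T))|^2\le CN^{2s}\|Q(\alpha u_0)\|^2+C_K(\eta+N^{-1})+C\Big|\int_0^TN^{2s}(v\partial_xz,Q^2z)\,dt\Big|,
\end{equation}
with constants independent of $\eta$. The first term on the right tends to $0$ as $N\to\infty$, because $\alpha u_0\in H^s$. We show next that the last term tends to $0$ for each fixed $\eta$. Since $\eta$ is arbitrary, \eqref{goal} will follow.

\emph{Step 3. The nonlinear term.}
Constants now depend on $\eta$ and $K$. After symmetrization,
$$N^{2s}(v\partial_xz,Q^2z)=2\pi^2i\sum_{\nu_1+\nu_2+\nu_3=0}\mathfrak m\ \widehat v(\nu_1)\widehat z(\nu_2)\widehat z(\nu_3),$$
where
$$\mathfrak m=N^{2s}\big(k_2Q(\nu_3)^2+k_3Q(\nu_2)^2\big)$$
and only the terms with $k_1k_2k_3\ne0$ contribute. Let $n_1\le n_2\le n_3$ be the moduli of the three frequencies, in increasing order. If $\mathfrak m\ne0$, then $2n_2\ge n_3\ge N/2$. We claim that
\begin{equation}\label{multiplier}
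|\mathfrak m|\le Cn_1n_2^sn_3^s.
\end{equation}
If $n_1\ge N/10$, this follows from $|\mathfrak m|\le2N^{2s}n_3$. If $n_1<N/10$, all three frequencies are $O(N)$. When the smallest is $\nu_2$, we have $Q(\nu_2)=0$ and $|\mathfrak m|\le N^{2s}|k_2|$. The case of $\nu_3$ is symmetric. When the smallest is $\nu_1$, we write
$$\mathfrak m=N^{2s}\big(-k_1Q(\nu_3)^2+k_3(Q(\nu_2)^2-Q(\nu_3)^2)\big).$$
Since $Q$ is even, $|Q(\nu_2)-Q(\nu_3)|\le C|\nu_1|/N$. This proves \eqref{multiplier}.

Fix a large $R$. By \eqref{multiplier} and Young's inequality, the terms with $n_1>R$ contribute $O(R^{2-s})$. In the other terms we replace $\alpha$ by its Fourier partial sum of order $R$. By \eqref{multiplier} again, the error is $O(R^{-1})$. Both bounds are uniform in $N$.

Let $\Pi$ be the projection on the frequencies $|l|\le|k|$, and put $\varphi=\Pi\Lambda^sv$. For $N$ large compared to $R$, what remains is a sum of at most $C_R$ expressions
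\begin{equation}\label{remaining}
\widehat v(t,\kappa')\sum_\nu c_\nu\,\widehat\varphi(t,\nu+\kappa)\ov{\widehat\varphi(t,\nu)}.
\end{equation}
Here $|\kappa|,|\kappa'|\le3R$, the first component of $\kappa$ is not zero, and the $c_\nu$ are independent of $t$ and bounded by $C_R$. The frequencies $\nu$ and $\nu+\kappa$ lie within distance $3R$ of the support of $Q$. For large $N$ they are therefore in the cone $|l|\le|k|$, outside $\mathcal R_2$, and of modulus at least $N/4$.

By \eqref{noshear}, the function $\widehat v(\cdot,\kappa')$ is bounded and its derivative is bounded in $L^1(0,T)$. Moreover $(\partial_t+L)\varphi=\partial_xr$, where
$$r=\Pi\Lambda^s\big(\partial_x^{-2}f-\tfrac12v^2\big)$$
is bounded in $L^1L^2$. By Lemma \ref{decorrelation}, the time integral of \eqref{remaining} has modulus at most $C_RN^{-1/2}$. Letting $N\to\infty$ and then $R\to\infty$, we see that the last term of \eqref{energy} tends to $0$. This proves \eqref{goal} and the theorem.
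\end{proof}

\end{document}
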